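\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Trilinear Kloosterman sums over arbitrarily short intervals and sumsets of reciprocals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be a prime and let $I_1,I_2,I_3\subset\F_p^*$ be intervals of length at least $p^{\e}$ in arbitrary position. For every $\e>0$ we prove a power saving in
$$
\sum_{x\in I_1}\sum_{y\in I_2}\sum_{z\in I_3}\alpha_1(x)\alpha_2(y)\alpha_3(z)\,e_p\Bigl(\frac{a}{xyz}\Bigr),
$$
uniformly in $a\ne0$ and in the bounded weights $\alpha_i$. The estimate of Bourgain and Garaev for intervals of this length requires a number of variables of order $\e^{-1/2}$. Our bound extends to general rational functions, and one of the intervals may be replaced by an arbitrary set. We apply it to bilinear sums and to sumsets of reciprocals.
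\end{abstract}

\section{Introduction}

Throughout, $p$ is a prime, $\F_p$ is the field with $p$ elements, and $e_p(z)=e^{2\pi iz/p}$. An interval in $\F_p$ is a set of consecutive residues. For $X\subset\F_p^*$ we write $X^{-1}$ for the set of inverses of its elements, and $kX$ for the set of sums of $k$ of its elements.

The reciprocals of a short interval $I$ are much better understood when $I$ starts at the origin. In that case one can clear denominators and turn congruences into equations. This is the basis of Karatsuba's method~\cite{Kar}, which handles very short intervals. When the position of $I$ is arbitrary, the integers involved are too large for this. Bourgain~\cite{B} proved in this generality that, for $k=k(\eta)$,
\begin{equation}\label{eq:Bourgain}
|k(I^{-1})|\gg p^{-\eta}\min\{|I|^2,p\}.
\end{equation}
Bourgain and Garaev~\cite{BG} went further for small intervals by means of resultants. Together with sum-product estimates, this gave them a power saving for $n$-linear Kloosterman sums over arbitrary intervals of length greater than $p^{C/n^2}$. Thus shorter intervals had to be paid for with more variables.

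We show here that three variables are enough for every length $p^{\e}$. The proof is elementary and uses neither sum-product estimates nor the Weil bound. Its main point is to restrict the phases to a family of curves along which they have very few distinct poles.

The results are stated in section 2, the principal ones being Theorems~\ref{thm:kloost} and~\ref{thm:main}. Section 3 collects standard inequalities, and sections 4 and 5 contain three lemmas. The estimates of exponential sums are proved in section 6 and the additive results in section 7. In section 8 we say what remains open.

\section{Statement of results}

\subsection{Sums of reciprocals}

In this subsection $\e,\eta\in(0,1)$ are fixed, all intervals lie in $\F_p^*$, and implied constants may depend on $\e$ and $\eta$.

For $|I|=p^{\e}$, the lower bound for $|k(I^{-1})|$ supplied by~\cite[Theorem 4]{BG} has an exponent of order $\sqrt{\e}$. For products of two intervals we obtain an exponent arbitrarily close to $1$, however small $\e$ is.

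\begin{theorem}\label{thm:energy}
There is $k=k(\e,\eta)$ with the following property. If $|I_1|,|I_2|\ge p^{\e}$, then the number $J_{2k}$ of solutions in $\F_p$ of
$$
\frac1{x_1y_1}+\dots+\frac1{x_ky_k}=\frac1{x_{k+1}y_{k+1}}+\dots+\frac1{x_{2k}y_{2k}},\qquad x_i\in I_1,\ y_i\in I_2,
$$
satisfies
$$
J_{2k}\ll (|I_1||I_2|)^{2k}p^{-1+\eta}.
$$
Consequently $|k(I_1^{-1}I_2^{-1})|\gg p^{1-\eta}$.
\end{theorem}

This is sharp up to the factor $p^{\eta}$, since always $J_{2k}\ge(|I_1||I_2|)^{2k}/p$.

For a single interval, \eqref{eq:Bourgain} gives sumsets of size $p^{1-\eta}$ for every $\eta$ once the length reaches $p^{1/2}$. We lower this exponent to $1/3$.

\begin{theorem}\label{thm:third}
There is $k=k(\e,\eta)$ such that every interval $I$ with $|I|\ge p^{1/3+\e}$ satisfies
$$
|k(I^{-1})|\gg p^{1-\eta}.
$$
\end{theorem}

With three intervals every residue is represented.

\begin{theorem}\label{thm:cover}
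There is an integer $k\le C\e^{-10}$, with $C$ absolute, such that if $|I_1|,|I_2|,|I_3|\ge p^{\e}$ and $\lambda\in\F_p$, then the equation
$$
\frac1{x_1y_1z_1}+\dots+\frac1{x_ky_kz_k}=\lambda,\qquad x_i\in I_1,\ y_i\in I_2,\ z_i\in I_3,
$$
has $(|I_1||I_2||I_3|)^k\bigl(p^{-1}+O(p^{-2})\bigr)$ solutions.
\end{theorem}

\subsection{Multilinear Kloosterman sums}

From now on $\alpha_i$ and $\gamma$ denote complex-valued functions bounded by $1$ in absolute value. For intervals $I_1,\dots,I_n\subset\F_p^*$ put
$$
S_n(a,b)=\sum_{x_1\in I_1}\dots\sum_{x_n\in I_n}\alpha_1(x_1)\cdots\alpha_n(x_n)\,
e_p\Bigl(\frac{a}{x_1\cdots x_n}+bx_1\cdots x_n\Bigr)
$$
and $S_n(a)=S_n(a,0)$.

When the weights are additive characters, $S_n(a)$ is the incomplete multiple Kloosterman sum estimated by Luo~\cite{Luo} and Shparlinski~\cite{Shp} through bounds of Burgess. Bourgain~\cite{B} obtained a power saving for $n=2$ and $|I_1||I_2|>p^{1/2+\e}$. His bound was made explicit by Baker~\cite{Bak} and extended to boxes in finite fields by Mohammadi~\cite{Moh}. For $a\ne0$ and intervals of length $N$ in arbitrary position, Theorems 11--13 of~\cite{BG} give a power saving in each of the ranges
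$$
N>p^{1/(3n)+\e}\quad(n\ge7),\qquad N>p^{C/n^2},\qquad N>p^{1/(2n)+\e}.
$$
For $n=3$ the last condition reads $N>p^{1/6+\e}$. The next theorem replaces all three conditions by $N\ge p^{\e}$.

\begin{theorem}\label{thm:kloost}
Let $n\ge3$ and $0<\e\le1$, and suppose that $|I_1|,|I_2|,|I_3|\ge p^{\e}$. Then for all $a\in\F_p^*$ and $b\in\F_p$,
$$
S_n(a,b)\ll p^{-c\e^{10}}|I_1|\cdots|I_n|.
$$
Both $c>0$ and the implied constant are absolute.
\end{theorem}

Since $\e$ may depend on $p$, the bound is nontrivial for intervals of length $\exp(C(\log p)^{9/10})$, with $C$ a large constant.

Theorem~\ref{thm:kloost} is a case of the following estimate. The degree of a rational function means the larger of the degrees of its numerator and denominator in lowest terms.

\begin{theorem}\label{thm:main}
Let $f,g\in\F_p(X)$ be nonconstant and of degree at most $D$, and assume that $f$ is not a polynomial. Let $0<\e,\sigma\le1$, let $I_1,I_2\subset\F_p$ be intervals, and let $Z\subset\F_p$ be any set, with
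$$
|I_1|,|I_2|\ge p^{\e},\qquad |Z|\ge p^{\sigma}.
$$
For each $z\in Z$ let $P_z\in\F_p[X,Y]$ have total degree at most $D$. Then
$$
\sum_{x\in I_1}\sum_{y\in I_2}\Bigl|\sum_{z\in Z}\gamma(z)\,e_p\bigl(zf(x)g(y)+P_z(x,y)\bigr)\Bigr|
\ll p^{-c\e^8\sigma^2}|I_1||I_2||Z|,
$$
where the poles of $f$ and $g$ are left out of the summation. The constant $c>0$ and the implied constant depend only on $D$.
\end{theorem}

The assumption that $f$ has a finite pole cannot be dropped. For $f=g=X$, $P_z=0$ and three short initial intervals there is no cancellation.

For bilinear sums we obtain a power saving over intervals of length $p^{\e}$ in two situations. The first is that of all primes and nearly all $a$.

\begin{corollary}\label{cor:bilinear}
Let $0<\e,\eta\le1$ and $|I_1|,|I_2|\ge p^{\e}$. For all $a\in\F_p$ outside a set of fewer than $p^{\eta}$ elements, which does not depend on the weights,
$$
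S_2(a)\ll p^{-c\e^8\eta^2}|I_1||I_2|.
$$
Both $c>0$ and the implied constant are absolute.
\end{corollary}

The second is that of almost all primes and all $a$. Its proof is independent of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:almost}
For every $0<\e<1$ there is $\delta>0$ such that all but $O_\e(M^{1-\e/4})$ primes $p\in[M,2M]$ have the following property. For all intervals with $|I_1|,|I_2|\ge p^{\e}$, all weights and all $a\in\F_p^*$,
$$
S_2(a)\ll_\e p^{-\delta}|I_1||I_2|.
$$
\end{theorem}

\section{Preliminaries}

We write $\E$ and $\Prob$ for expectation and probability. All random variables take finitely many values.

Let $F\ge0$, let $\xi_1,\dots,\xi_s$ be copies of a random variable $\xi$, and let $\zeta_1,\dots,\zeta_t$ be copies of $\zeta$, all of these being independent. Two applications of H\"older's inequality give
\begin{equation}\label{eq:grid}
\E\prod_{i=1}^s\prod_{j=1}^tF(\xi_i,\zeta_j)\ge\Bigl(\E\prod_{j=1}^tF(\xi,\zeta_j)\Bigr)^s\ge\bigl(\E F(\xi,\zeta)\bigr)^{st}.
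\end{equation}

For $G\in\Z[X]$ let $\|G\|$ be the sum of the absolute values of its coefficients. The Mahler measure of $G$ lies between $2^{-\deg G}\|G\|$ and $\|G\|$, is multiplicative, and is at least $1$ if $G\neq0$. Hence, if $G$ divides a nonzero polynomial $G_0$ in $\Z[X]$, then
\begin{equation}\label{eq:divisor}
\|G\|\le2^{\deg G}\|G_0\|.
\end{equation}

Two further facts are used only for Theorem~\ref{thm:almost}. For $X\subset\F_p$ let $E_k(X)$ count the solutions of $x_1+\dots+x_k=x_{k+1}+\dots+x_{2k}$ in $X$. For $a\ne0$ one has the standard consequence of H\"older's inequality (see~\cite[section 10.2]{BG})
\begin{equation}\label{eq:bilinear}
\Bigl|\sum_{x\in X}\sum_{y\in Y}\alpha_1(x)\alpha_2(y)e_p(axy)\Bigr|^{2k^2}\le p\,(|X||Y|)^{2k^2-2k}E_k(X)E_k(Y).
\end{equation}
The other fact is~\cite[Lemma 6]{BG}.

\begin{lemma}\label{lem:BG}
Fix $k\ge1$. Uniformly in $\zeta\in\C$, the equation
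$$
\frac1{\zeta+v_1}+\dots+\frac1{\zeta+v_k}=\frac1{\zeta+v_{k+1}}+\dots+\frac1{\zeta+v_{2k}}
$$
has at most $V^{k+o(1)}$ solutions in integers $1\le v_l\le V$.
\end{lemma}

\section{Rational functions with a fixed denominator}

The next lemma is a form of Mordell's moment argument~\cite{Mor}. It gives cancellation in a short sum on average, provided that the numerator of the phase is sufficiently spread out.

\begin{lemma}\label{lem:moment}
Let $k,V<p$ be positive integers and let $\Delta\in\F_p[X]$. Let $|\theta(v)|\le1$ for $1\le v\le V$, and put
$$
T(A)=\frac1V\sum_{\substack{1\le v\le V\\ \Delta(v)\ne0}}\theta(v)\,e_p\Bigl(\frac{A(v)}{\Delta(v)}\Bigr).
$$
If $A\in\F_p[X]$ is a random polynomial of degree less than $2k$, and $A'$ is an independent copy of it, then
$$
\E|T(A)|\le p\,\Prob(A=A')^{1/(2k)}\,(k/V)^{1/2}.
$$
\end{lemma}

\begin{proof}
Sum $|T(A)|^{2k}$ over all $p^{2k}$ polynomials of degree less than $2k$. By orthogonality, only the tuples $(v_1,\dots,v_{2k})$ with
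$$
\sum_{l\le k}\frac{v_l^j}{\Delta(v_l)}=\sum_{l>k}\frac{v_l^j}{\Delta(v_l)}\qquad(0\le j<2k)
$$
contribute. Let $n_w$ be the number of occurrences of $w$ in the first half of the tuple minus the number in the second half. Then $\sum_w n_ww^j/\Delta(w)=0$ for $0\le j<2k$, where $w$ runs over at most $2k$ distinct residues. The Vandermonde determinant shows that $p\mid n_w$ for each $w$. As $|n_w|\le k<p$, the second half is a permutation of the first. Therefore
$$
\sum_{\deg A<2k}|T(A)|^{2k}\le p^{2k}k!\,V^{-k}\le p^{2k}(k/V)^k.
$$
The lemma follows, because the H\"older and Cauchy--Schwarz inequalities give
$$
(\E|T(A)|)^{2k}\le(\E|T(A)|^k)^2\le\Prob(A=A')\sum_{\deg A<2k}|T(A)|^{2k}.
$$
\end{proof}

\section{Polynomials with small coefficients}

We show that a polynomial of large degree with small random coefficients is well spread modulo a given $Q\in\F_p[X]$, unless $Q$ has a root of a special kind. The argument is due to Konyagin~\cite{Kon}. Versions of it appear in~\cite{BV} and~\cite{VX}; as in the latter paper, we use one auxiliary polynomial to control the degree and another to control the height.

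For positive integers $m\le u$, let $\cR(m,u)$ be the set of all roots in $\overline{\F}_p$ of primitive polynomials $G\in\Z[X]$ with
$$
\deg G<u,\qquad\|G\|\le2^uu^2p^{m/u^2}.
$$
A primitive polynomial is nonzero modulo $p$, so
\begin{equation}\label{eq:R}
|\cR(m,u)|\le u\bigl(3\cdot2^uu^2p^{m/u^2}\bigr)^u\le e^{O(u^2)}p^{m/u}.
\end{equation}

\begin{lemma}\label{lem:spread}
Let $Q\in\F_p[X]$ have degree $m\ge1$. Let $u\ge m$ and $B$ be integers with $u^2p^{m/u}\le B\le p/4$, and put $d=2u^2$. Suppose that $Q$ has no root in $\cR(m,u)$. If $c_0,\dots,c_d$ are independent and uniform in $\{1,\dots,B\}$, then for every $W\in\F_p[X]$
$$
\Prob\bigl(c_0+c_1X+\dots+c_dX^d\equiv W \bmod Q\bigr)\le16^{d+1}p^{-m}.
$$
\end{lemma}

\begin{proof}
Let $\Gamma\subset\F_p^{d+1}$ be the space of coefficient vectors of the multiples of $Q$ of degree at most $d$. It has $p^{d+1-m}$ elements. Put $H=\lfloor p/(2B)\rfloor\ge p/(4B)$. We claim that an integer vector $h=(h_0,\dots,h_d)$ with all $|h_i|<H$ which is orthogonal to $\Gamma$ modulo $p$ must vanish.

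Define a linear form $\Lambda$ on the polynomials in $\Q[X]$ of degree at most $d$ by $\Lambda(X^i)=h_i$. For any positive integer $w$, there are more than $p^m$ integer polynomials of degree less than $w$ with coefficients in $[0,p^{m/w}]$, so two of them agree in $\F_p[X]/(Q)$. Taking $w=u$ and $w=u^2$, we find nonzero $G_1,G_2\in\Z[X]$, both divisible by $Q$ modulo $p$, with
$$
\deg G_1<u,\quad\|G_1\|\le B,\qquad\deg G_2<u^2,\quad\|G_2\|\le u^2p^{m/u^2}\le B.
$$
Whenever $\deg(X^iG_j)\le d$, the integer $\Lambda(X^iG_j)$ is divisible by $p$ and is less than $HB<p$ in absolute value. Hence it is zero.

Let $G$ be a primitive greatest common divisor of $G_1$ and $G_2$ in $\Q[X]$. Any multiple of $G$ of degree at most $d$ can be written as $U_1G_1+U_2G_2$ with $U_1,U_2\in\Q[X]$ and $\deg U_1<\deg G_2$. Since $\deg G_1+\deg G_2\le d$, both summands have degree at most $d$. Thus $\Lambda$ vanishes on all such multiples, and in particular on $G,XG,\dots,X^{m-1}G$.

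We have $\deg G<u$, and \eqref{eq:divisor} gives $\|G\|\le2^u\|G_2\|$. So the roots of $G$ modulo $p$ lie in $\cR(m,u)$, and $G$ is a unit of $\F_p[X]/(Q)$. The reduction of $\Lambda$ modulo $p$ is therefore a linear form on $\F_p[X]/(Q)$ which vanishes on a basis. It follows that $h\equiv0\pmod p$, and the claim is proved.

Now put $\omega(c)=|H^{-1}\sum_{h=1}^He_p(hc)|^2$. For $|c|\le B$ we have $\omega(c)\ge4/\pi^2>1/4$. By orthogonality and the claim,
$$
\sum_{(c_0,\dots,c_d)\in\Gamma}\omega(c_0)\cdots\omega(c_d)=|\Gamma|H^{-d-1}\le(4B)^{d+1}p^{-m}.
$$
So $\Gamma$ has at most $(16B)^{d+1}p^{-m}$ points in $[-B,B]^{d+1}$. Taking differences, the same number bounds the points of any coset of $\Gamma$ in $[1,B]^{d+1}$.
\end{proof}

We also need this spreading to survive the application of a rational function. Let $g=g_1/g_2$ be in lowest terms. Call $W\in\F_p[X]/(Q)$ \emph{regular} if $g_2(W)$ and $(g_1'g_2-g_1g_2')(W)$ are units of this ring.

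\begin{lemma}\label{lem:regular}
Let $g$ be nonconstant of degree at most $D<p$, and let $1\le m=\deg Q\le D$. Then at most $3D^2p^{m-1}$ elements of $\F_p[X]/(Q)$ are not regular. On the regular elements, the map $W\mapsto g(W)$ takes each value at most $D^D$ times.
\end{lemma}

\begin{proof}
Since $g$ is nonconstant and $D<p$, the polynomial $g_2(g_1'g_2-g_1g_2')$ is nonzero. If $W$ is not regular, then for some root $\rho$ of $Q$ the value $W(\rho)$ is one of the at most $3D$ roots of this polynomial. Given $\rho$ and $W(\rho)$, the constant coefficient of $W$ is determined by its other $m-1$ coefficients. This proves the first statement.

For the second, by the Chinese remainder theorem it is enough to obtain the bound $D$ when $Q$ is a power of an irreducible polynomial $\pi$. Fix a value $\lambda$ and put $\Phi=g_1-\lambda g_2$. Modulo $\pi$ this is a nonzero polynomial over a field, so it has at most $D$ roots. Suppose that $W$ and $W'$ are regular roots of $\Phi$ which agree modulo $\pi$. Then $0=\Phi(W')-\Phi(W)=(W'-W)U$, where
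$$
U\equiv\Phi'(W)=\frac{(g_1'g_2-g_1g_2')(W)}{g_2(W)}\pmod\pi.
$$
Thus $U$ is a unit and $W'=W$.
\end{proof}

\section{Proof of Theorems~\ref{thm:kloost}--\ref{thm:almost}}

\subsection{Proof of Theorem~\ref{thm:main}}

As in the methods of Vinogradov and Burgess, we convert one large sum into many large short sums and compare with a mean value. For $f=g=1/X$ the plan is as follows. We substitute $x=x_i+v$ and $y=\psi_j(v)$, where $1\le v\le V$ and the $\psi_j$ are random polynomials of degree $d$. This leads to the phases
$$
\sum_{i=1}^s\sum_{j=1}^t\frac{z_{ij}}{(x_i+v)\psi_j(v)},\qquad z_{ij}\in Z.
$$
There are $st$ parameters $z_{ij}$, but only $s+dt$ poles. The residues $\sum_jz_{ij}/\psi_j(-x_i)$ at the points $-x_i$ are independent and nearly uniform in $\F_p$. We know nothing about the remaining residues, which costs a factor $p^{O(dt)}$. But the mean value gains a factor $V^{s/2}$, and this prevails when $s$ is large.

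\medskip
\noindent{\it Step 1: parameters.} Implied constants depend only on $D$. We may assume that
$$
L=\e^8\sigma^2\log p
$$
is sufficiently large in terms of $D$, as otherwise the theorem is trivial. Let $N=\lceil p^{\e}\rceil$. Each $I_i$ is covered by at most $2|I_i|/N$ intervals of length $N$. So we may assume that $I_i=\{a_i+1,\dots,a_i+N\}$, and we regard these as sets of integers.

For $(x,y)\in I_1\times I_2$ away from the poles put
$$
F(x,y)=\frac1{|Z|}\Bigl|\sum_{z\in Z}\gamma(z)\,e_p\bigl(zf(x)g(y)+P_z(x,y)\bigr)\Bigr|,
$$
and let $F=0$ on the rest of $\Z^2$. We have to show that $\mu=N^{-2}\sum_{x,y}F(x,y)$ is $O(e^{-cL})$.

Write $f=f_1/f_2$ and $g=g_1/g_2$ in lowest terms, and let $m=\deg f_2$. By assumption $1\le m\le D$. Put
$$
u=\lceil4D/\e\rceil,\qquad d=2u^2,\qquad B=\lfloor N^{1/2}\rfloor,\qquad V=\lfloor N^{1/(4d)}\rfloor,
$$
$$
t=\lceil D/\sigma\rceil,\qquad s=\Bigl\lceil\frac{32Ddt\log p}{\log V}\Bigr\rceil.
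$$
Then $d\asymp\e^{-2}$, $\log V\asymp\e^3\log p$, $t\asymp\sigma^{-1}$ and $s\asymp\e^{-5}\sigma^{-1}$. Hence
\begin{equation}\label{eq:sizes}
\frac{\log V}{st}\asymp L,\qquad s\ge dt.
\end{equation}
In particular, each factor of size $e^{O(s)}$ appearing below is at most $V^{1/100}$. Since $p^{m/u}\le N^{1/4}$, the numbers $u$ and $B$ satisfy the conditions of Lemma~\ref{lem:spread}.

\medskip
\noindent{\it Step 2: restriction to curves.} Let $x$ be uniform in $\{a_1-N+1,\dots,a_1+N\}$, and let
$$
\psi(X)=y+c_0+c_1X+\dots+c_dX^d.
$$
Here $y$ is uniform in $\{a_2-N+1,\dots,a_2+N\}$, the $c_l$ are uniform in $\{1,\dots,B\}$, and all the variables are independent. For $1\le v\le V$ we have
$$
0\le\psi(v)-y\le(d+1)BV^d\le N.
$$
Thus $(x+v,\psi(v))$ takes each value in $I_1\times I_2$ with probability $1/(4N^2)$, and $\E F(x+v,\psi(v))=\mu/4$.

Take independent copies $x_1,\dots,x_s$ of $x$ and $\psi_1,\dots,\psi_t$ of $\psi$. We call a choice of these a \emph{configuration}. Applying \eqref{eq:grid} for each $v$, we get
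\begin{equation}\label{eq:Pi}
(\mu/4)^{st}\le\E\,\Pi,\qquad\text{where}\quad\Pi=\frac1V\sum_{v=1}^V\prod_{i=1}^s\prod_{j=1}^tF(x_i+v,\psi_j(v)).
\end{equation}

\medskip
\noindent{\it Step 3: most configurations are good.} Let $Q_i(X)=f_2(x_i+X)$. We call a configuration \emph{good} if
\begin{itemize}
\item[(i)] the $Q_i$ are pairwise coprime and have no roots in $\cR(m,u)$;
\item[(ii)] each $\psi_j$ is regular modulo each $Q_i$;
\item[(iii)] for each $i$, the proportion $\tau_i$ of tuples $(z_1,\dots,z_t,z_1',\dots,z_t')\in Z^{2t}$ with
\begin{equation}\label{eq:collision}
\sum_{j=1}^t(z_j-z_j')\,g(\psi_j)\equiv0\pmod{Q_i}
\end{equation}
is at most $V^{1/8}p^{-m}$.
\end{itemize}

The variable $x$ falls in a given residue class modulo $p$ with probability at most $1/N$. By \eqref{eq:R}, condition (i) therefore fails with probability at most
$$
\frac{s^2D^2+sD|\cR(m,u)|}{N}\le N^{-1/2}.
$$

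Fix $x_1,\dots,x_s$ satisfying (i). By Lemma~\ref{lem:spread}, $\psi_j$ takes each value modulo $Q_i$ with probability at most $16^{d+1}p^{-m}$. By Lemma~\ref{lem:regular}, condition (ii) fails with probability at most
$$
3D^2st\,16^{d+1}p^{-1}\le N^{-1/2}.
$$

Now fix $i$ and a tuple in $Z^{2t}$ with $z_j\ne z_j'$ for some $j$. Once the polynomials other than $\psi_j$ are chosen, \eqref{eq:collision} determines $g(\psi_j)$ modulo $Q_i$. By the same two lemmas, (ii) and \eqref{eq:collision} hold together with probability at most $D^D16^{d+1}p^{-m}$. The tuples with $z_j=z_j'$ for all $j$ form a proportion $|Z|^{-t}\le p^{-m}$. Setting $\tau_i=0$ when (ii) fails, we obtain
$$
\E\,\tau_i\le2D^D16^{d+1}p^{-m}.
$$
By Markov's inequality, the probability that (ii) holds and (iii) fails is at most $2sD^D16^{d+1}V^{-1/8}$. Altogether,
\begin{equation}\label{eq:bad}
\Prob(\text{the configuration is not good})\le V^{-1/10}.
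\end{equation}

\medskip
\noindent{\it Step 4: the estimate for a good configuration.} Fix a good configuration. For a matrix $\mathbf z=(z_{ij})\in Z^{s\times t}$ put
$$
R_{\mathbf z}(X)=\sum_{i=1}^s\sum_{j=1}^t\Bigl(z_{ij}f(x_i+X)g(\psi_j(X))+P_{z_{ij}}(x_i+X,\psi_j(X))\Bigr).
$$
These functions have the common denominator
$$
\Delta(X)=\prod_{i=1}^sQ_i(X)\prod_{j=1}^tg_2(\psi_j(X)),
$$
and the polynomial $A_{\mathbf z}=\Delta R_{\mathbf z}$ satisfies
$$
\deg A_{\mathbf z}\le\deg\Delta+D+Dd\le ms+3Ddt.
$$
Let $k$ be the least integer with $2k>ms+3Ddt$. Then
\begin{equation}\label{eq:k}
s\le2k\le ms+4Ddt\ll s.
\end{equation}

In each nonzero term of $\Pi$, replace every absolute value by multiplication by a complex number of modulus one, and expand the product. This gives
$$
\Pi\le\E_{\mathbf z}\Bigl|\frac1V\sum_{\substack{1\le v\le V\\ \Delta(v)\ne0}}\theta(v)\,e_p\Bigl(\frac{A_{\mathbf z}(v)}{\Delta(v)}\Bigr)\Bigr|.
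$$
Here $\mathbf z$ is uniform in $Z^{s\times t}$. The numbers $\theta(v)$ have modulus $0$ or $1$, and they depend on the configuration but not on $\mathbf z$.

Suppose that $A_{\mathbf z}=A_{\mathbf z'}$, and fix $i$. By (i) and (ii), the terms of $R_{\mathbf z}-R_{\mathbf z'}$ coming from the other rows have no poles at the roots of $Q_i$. Neither do the polynomial terms. Hence
$$
\frac{f_1(x_i+X)}{Q_i(X)}\sum_{j=1}^t(z_{ij}-z_{ij}')\,g(\psi_j(X))
$$
has no poles there. Since $f_1(x_i+X)$ is coprime to $Q_i$, the $i$-th rows of $\mathbf z$ and $\mathbf z'$ satisfy \eqref{eq:collision}. For independent uniform $\mathbf z$ and $\mathbf z'$, these $s$ conditions involve different rows and are independent. So (iii) gives
$$
\Prob(A_{\mathbf z}=A_{\mathbf z'})\le\tau_1\cdots\tau_s\le V^{s/8}p^{-ms}.
$$
From Lemma~\ref{lem:moment}, \eqref{eq:k} and the definition of $s$ we now obtain
$$
\Pi\le p^{(2k-ms)/(2k)}\,V^{s/(16k)}\Bigl(\frac kV\Bigr)^{1/2}
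\le p^{4Ddt/s}\,V^{1/8}\Bigl(\frac kV\Bigr)^{1/2}\le k^{1/2}V^{-1/4}\le V^{-1/10}.
$$

Finally, $\Pi\le1$ for every configuration. Thus \eqref{eq:Pi} and \eqref{eq:bad} give $(\mu/4)^{st}\le2V^{-1/10}$. By \eqref{eq:sizes},
$$
\mu\le8V^{-1/(10st)}\le8e^{-cL},
$$
and Theorem~\ref{thm:main} is proved.

\subsection{Proof of Theorem~\ref{thm:kloost} and Corollary~\ref{cor:bilinear}}

For Theorem~\ref{thm:kloost}, fixing $x_4,\dots,x_n$ reduces us to $n=3$. We then apply Theorem~\ref{thm:main} with $f=g=1/X$, $D=2$, $\sigma=\e$ and $Z=\{a/x_3:\ x_3\in I_3\}$. For $z=a/x_3$ we take $\gamma(z)=\alpha_3(x_3)$ and $P_z=bx_3XY$.

For Corollary~\ref{cor:bilinear}, the Cauchy--Schwarz inequality, used twice, gives $|S_2(a)|^4\le(|I_1||I_2|)^4U(a)$, where
$$
U(a)=\frac1{(|I_1||I_2|)^2}\sum_{x,x'\in I_1}\ \sum_{y,y'\in I_2}e_p\Bigl(a\Bigl(\frac1x-\frac1{x'}\Bigr)\Bigl(\frac1y-\frac1{y'}\Bigr)\Bigr)\ge0.
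$$
For each pair $x',y'$ apply Theorem~\ref{thm:main} with $f=1/X-1/x'$ and $g=1/X-1/y'$. It shows that the average of $U$ over any set of at least $p^{\eta}$ elements is at most $Cp^{-c\e^8\eta^2}$, with absolute constants. Hence $U(a)$ exceeds this number for fewer than $p^{\eta}$ values of $a$. The function $U$ does not involve the weights, so the corollary follows.

\subsection{Proof of Theorem~\ref{thm:almost}}

We average the resultant argument of~\cite[section 9.4]{BG} over the prime, in the spirit of~\cite{BGKS}. Implied constants depend on $\e$, and $M$ is large. Put
$$
\kappa=\e/4,\qquad V=\lfloor M^{\kappa}\rfloor,\qquad k=\lceil2/\kappa\rceil,
$$
so that $V^k\ge M$. For a prime $p\in[M,2M]$ and $r\in\F_p$ let $E(p,r)=E_k(X_r)$, where $X_r$ is the set of inverses of the nonzero elements among $r+1,\dots,r+V$. Call the pair $(p,r)$ \emph{bad} if
$$
E(p,r)\ge V^{2k}M^{-1/2-\kappa}.
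$$

For $\mathbf v\in\{1,\dots,V\}^{2k}$, collect equal terms to write
$$
\sum_{l\le k}\frac1{X+v_l}-\sum_{l>k}\frac1{X+v_l}=\sum_w\frac{n_w}{X+w}=\frac{G_{\mathbf v}(X)}{\prod_w(X+w)},
$$
with distinct $w$ and nonzero integers $n_w$. We have $G_{\mathbf v}=0$ for at most $k!V^k$ tuples. For the others, $G_{\mathbf v}$ has degree less than $2k$ and coefficients of size $M^{O(1)}$. It is also nonzero modulo $p$, as its values at the points $-w$ show.

A given $\zeta\in\C$ is a root of $G_{\mathbf v}$ for at most $V^{k+o(1)}$ tuples. This follows from Lemma~\ref{lem:BG} after deleting any entries $v_l=-\zeta$, which must occur equally often in the two halves of such a tuple.

If $(p,r)$ is bad, then $E(p,r)\ge V^kM^{1/4}$. Hence there are $\gg E(p,r)^2$ pairs $\mathbf v,\mathbf v'$ for which $G_{\mathbf v}$ and $G_{\mathbf v'}$ are nonzero, have no common complex root, and both vanish at $r$ modulo $p$. The resultant of such a pair is a nonzero multiple of $p$ of size $M^{O(1)}$. So a given pair $\mathbf v,\mathbf v'$ arises from $O(1)$ primes $p$, and from at most $2k$ values of $r$ for each of them. As there are $V^{4k}$ pairs in all, the number of bad $(p,r)$ is $O(M^{1+2\kappa})$. Therefore all but $O(M^{1-\kappa})$ primes have at most $M^{3\kappa}$ bad values of $r$.

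Fix such a prime and extend the weights by zero outside the intervals. Then
$$
S_2(a)=\frac1{V^2}\sum_{r_1,r_2\in\F_p}\ \sum_{v_1,v_2=1}^V\alpha_1(r_1+v_1)\alpha_2(r_2+v_2)\,e_p\Bigl(\frac a{(r_1+v_1)(r_2+v_2)}\Bigr),
$$
where terms of zero weight are omitted. At most $2|I_i|$ values of $r_i$ contribute. The terms with $r_1$ or $r_2$ bad give
$$
O\bigl(M^{3\kappa}(|I_1|+|I_2|)\bigr)=O(M^{-\kappa}|I_1||I_2|).
$$
For all other $r_1,r_2$, inequality \eqref{eq:bilinear} bounds the inner sum by $O(V^2M^{-\kappa/k^2})$. This proves the theorem with $\delta=\kappa/k^2$.

\section{Proof of Theorems~\ref{thm:energy}--\ref{thm:cover}}

\subsection{Proof of Theorems~\ref{thm:energy} and~\ref{thm:cover}}

Take all the weights equal to $1$. By Corollary~\ref{cor:bilinear},
$$
J_{2k}=\frac1p\sum_{a\in\F_p}|S_2(a)|^{2k}\ll_k(|I_1||I_2|)^{2k}\bigl(p^{-1+\eta}+p^{-2kc\e^8\eta^2}\bigr).
$$
Choosing $k=\lceil1/(c\e^8\eta^2)\rceil$ gives the first statement of Theorem~\ref{thm:energy}. The second follows from the Cauchy--Schwarz inequality, which shows that the sumset has at least $(|I_1||I_2|)^{2k}/J_{2k}$ elements.

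The number of solutions in Theorem~\ref{thm:cover} is $p^{-1}\sum_aS_3(a)^ke_p(-a\lambda)$. The value $a=0$ gives the main term. For $k=\lceil2/(c\e^{10})\rceil$, Theorem~\ref{thm:kloost} bounds the rest by $O(p^{-2}(|I_1||I_2||I_3|)^k)$.

\subsection{Proof of Theorem~\ref{thm:third}}

We may assume that $p$ is large. We show that $I$ contains a dilate of a product of two short intervals.

Let $x_0$ be a middle element of $I$. By Dirichlet's theorem there are integers $q$ and $r$ with
$$
qx_0\equiv r\pmod p,\qquad1\le q\le p^{1/3},\qquad|r|\le p^{2/3}.
$$
Choose an integer $b_1\equiv1\pmod q$ in $[p^{1/3},2p^{1/3}]$, and then an integer $b_2\equiv r\pmod q$ with $|b_2-r/b_1|\le q$. Then $|b_2|\le2p^{1/3}$, and $(b_1b_2-r)/q$ is an integer of absolute value at most $b_1$.

Let $V=\lceil p^{\e/3}\rceil$. For $1\le v,w\le V$ the integer
$$
\frac{(b_1+qv)(b_2+qw)-r}{q}=\frac{b_1b_2-r}{q}+b_1w+b_2v+qvw
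$$
has absolute value at most $7p^{1/3}V^2<|I|/3$. Adding it to $x_0$, we find that in $\F_p$
$$
q\,(b_1q^{-1}+v)(b_2q^{-1}+w)\in I.
$$
Since $0\notin I$, the intervals $I_i=b_iq^{-1}+\{1,\dots,V\}$ lie in $\F_p^*$. The set $I^{-1}$ contains a dilate of $I_1^{-1}I_2^{-1}$, so Theorem~\ref{thm:energy}, with $\e/3$ in place of $\e$, completes the proof.

\section{Comments}

By the Erd\H os--Tur\'an inequality, Theorem~\ref{thm:kloost} also counts the solutions of $x_1x_2x_3x_4=\lambda$ with $\lambda\ne0$ and $x_i\in I_i$. If $|I_1|,|I_2|,|I_3|\ge p^{\e}$, their number is
$$
|I_1||I_2||I_3|\Bigl(\frac{|I_4|}p+O\bigl(p^{-c\e^{10}}\log p\bigr)\Bigr).
$$
We have made no attempt to optimize the exponent $\e^{10}$.

We have not proved a power saving for $S_2(a)$, over intervals of length $p^{\e}$, for every prime and every $a\ne0$ simultaneously. Corollary~\ref{cor:bilinear} and Theorem~\ref{thm:almost} each leave an exceptional set. In our argument the third variable is what allows the residues to vary while the poles stay fixed. Nor do we know whether Theorem~\ref{thm:third} holds for all intervals of length $p^{\e}$.

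\begin{thebibliography}{99}

\bibitem{Bak} R. C. Baker, `Kloosterman sums with prime variable', {\it Acta Arith.} {\bf 156} (2012), 351--372.

\bibitem{B} J. Bourgain, `More on the sum-product phenomenon in prime fields and its applications', {\it Int. J. Number Theory} {\bf 1} (2005), 1--32.

\bibitem{BG} J. Bourgain and M. Z. Garaev, `Sumsets of reciprocals in prime fields and multilinear Kloosterman sums', {\it Izv. Math.} {\bf 78} (2014), 656--707. Numbering as in arXiv:1211.4184.

\bibitem{BGKS} J. Bourgain, M. Z. Garaev, S. V. Konyagin and I. E. Shparlinski, `Multiplicative congruences with variables from short intervals', {\it J. Anal. Math.} {\bf 124} (2014), 117--147.

\bibitem{BV} E. Breuillard and P. P. Varj\'u, `Irreducibility of random polynomials of large degree', {\it Acta Math.} {\bf 223} (2019), 195--249.

\bibitem{Kar} A. A. Karatsuba, `Analogues of Kloosterman sums', {\it Izv. Math.} {\bf 59} (1995), 971--981.

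\bibitem{Kon} S. V. Konyagin, `Estimates for Gaussian sums and Waring's problem modulo a prime', {\it Trudy Mat. Inst. Steklov.} {\bf 198} (1992), 111--124.

\bibitem{Luo} W. Luo, `Bounds for incomplete hyper-Kloosterman sums', {\it J. Number Theory} {\bf 75} (1999), 41--46.

\bibitem{Moh} A. Mohammadi, `Bilinear Kloosterman sums over small boxes and uniformity of a random walk', preprint, arXiv:2608.01203.

\bibitem{Mor} L. J. Mordell, `On a sum analogous to a Gauss's sum', {\it Quart. J. Math.} {\bf 3} (1932), 161--167.

\bibitem{Shp} I. E. Shparlinski, `Bounds of incomplete multiple Kloosterman sums', {\it J. Number Theory} {\bf 126} (2007), 68--73.

\bibitem{VX} P. P. Varj\'u and M. W. Xu, `A random polynomial with multiplicative coefficients is almost surely irreducible', preprint, arXiv:2511.04240.

\end{thebibliography}
\end{document}
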